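# Irreducible polynomials with prescribed trace, norm, and almost all other coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moisio's estimate for the number of irreducible polynomials of degree $m$ over $\mathbb F_q$ with prescribed trace and norm saves a factor $q^{1/2}$ per prescribed coefficient over the Riemann hypothesis. We improve it in two ways. First, for every even $m\ge4$ we sharpen its best known form, due to Moisio and Wan, and obtain the optimal constant. Second, we prove a comparable saving for any number of prescribed first and last coefficients, and for arbitrary moduli, with a constant that is only exponential in $m$. Consequently, over any fixed field with $q>625^{1/\varepsilon}$, one can prescribe $(1-\varepsilon)m$ outer coefficients of an irreducible polynomial of large degree $m$.

## 1. Introduction

Let $q$ be a power of a prime $p$.

### Trace and norm

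For $a,b\in\mathbb F_q^*$, let $N_m(a,b)$ count the elements of $\mathbb F_{q^m}$ with trace $a$ and norm $b$. Let $P_m(a,b)$ count the irreducible polynomials $T^m-aT^{m-1}+\dots+(-1)^mb$.

The Riemann hypothesis gives $mP_m(a,b)$ with error $3q^{m/2}$ (Wan [W1]). Using Katz's bound for $N_m$ [K1], Moisio [M] reduced the error to $mq^{(m-2)/2}$ plus lower-order terms. Moisio and Wan [MW] then proved

$$\Bigl|N_m(a,b)-\frac{q^{m-1}-1}{q-1}\Bigr|\le (m-1)q^{(m-2)/2}.\tag{1}$$

To my knowledge, (1) remains the best general bound for $m\le\sqrt q$. For larger $m$, Gauss sums give a better error, of order $q^{(m-1)/2}$. See [AB] for further estimates and [W2] for an extension of (1) to semisimple algebras.

Let $\eta(x)$ be $0$, $1$ or $-1$ according as $x\in\mathbb F_q$ is zero, a nonzero square or a nonsquare.

**Theorem 1.** *For every $q$, every even $m\ge4$ and all $a,b\in\mathbb F_q^*$,*

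$$\Bigl|N_m(a,b)-\frac{q^{m-1}-1}{q-1}+\eta(a^m-m^mb)\,q^{(m-2)/2}\Bigr|\le (m-2)q^{(m-2)/2},$$

*and $0\le N_m(a,b)-mP_m(a,b)\le 2mq^{(m-4)/2}$. The constant $m-2$ cannot be lowered. For odd $m\ge3$, the constant $m-1$ in (1) cannot be lowered.*

The interval in Theorem 1 is always a proper subinterval of the one in (1). The degenerate case $a^m=m^mb$ was already treated separately in [MW]. The proof adapts a determinant computation of Rojas-León and Wan [RW].

### Many coefficients

Let $Q\in\mathbb F_q[T]$ be monic with $\nu$ distinct roots in $\overline{\mathbb F}_q$, and let $k\ge0$. Put $h=m-k-\deg Q$, and assume $1\le h<m$. For $A$ monic of degree $m$ and coprime to $Q$, let

$$I(A)=\{A+QU:\ \deg U<h\},$$

and let $\pi(A)$ be the number of irreducible polynomials in $I(A)$. Thus we prescribe the first $k$ coefficients after the leading one, and the residue modulo $Q$. Taking $Q=T^{k'}$ prescribes the last $k'$ coefficients. Moisio's problem is $k=k'=1$.

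The best previous results known to me are as follows.

* Weil's theorem for Hayes characters [H] gives $m\pi(A)$ with error $O((m-h)q^{m/2})$; see [G] for refinements. This is useful only for $h>m/2$.
* For fixed $m$ and $q\to\infty$, Bank, Bary-Soroker and Rosenzweig [BBR] obtain error $O_m(q^{h-1/2})$, except for very small $h$.
* For $Q=1$, Sawin [S1] obtains error $O\bigl((m+2)^{2m-h}q^{(h+\lceil h/p\rceil+1)/2}\bigr)$. This is trivial for fixed $q$ and large $m$.
* For $k=0$ and $Q$ squarefree, Sawin [S2] obtains asymptotics for $h\ge\varepsilon m$ and fixed $q\ge q_0(\varepsilon)$. This prescribes at most one coefficient. He leaves non-squarefree moduli open, for lack of a suitable compactification.
* For fixed $q$ and arbitrary moduli, Bagshaw [B], following Sawin and Shusterman [SS1], reaches $\deg Q<(\frac12+\frac1{62}-\varepsilon)m$ when $q$ is large in terms of $p$ and $\varepsilon$.

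Our main result is the following. Here $\varphi(Q)=\#(\mathbb F_q[T]/Q)^*$.

**Theorem 2.** *Put $\delta=\min\{\lfloor m/p\rfloor,\ \lceil h/p\rceil+\nu\}$. Then*

$$\Bigl|m\,\pi(A)-\frac{q^{m-k}}{\varphi(Q)}\Bigr|\le 16\cdot5^m\,q^{(h+\delta+1)/2}.$$

**Corollary 3.** *Fix $q$ and $0<\varepsilon<1$. Suppose that either*

*(a) $Q$ is a power of $T$ (possibly $1$) and $q^{\varepsilon(1-1/p)}>25$; or*

*(b) $Q$ is arbitrary and $q^{\varepsilon-1/p}>25$.*

*Then there is $\rho=\rho(q,\varepsilon)<1$ such that, uniformly in $k,Q,A$ with $k+\deg Q\le(1-\varepsilon)m$,*

$$\pi(A)=\bigl(1+O_q(\rho^m)\bigr)\frac{q^{m-k}}{m\,\varphi(Q)}.$$

The inequality in (a) holds in every characteristic once $q>625^{1/\varepsilon}$. So the proportion of outer coefficients that can be prescribed rises from about $1/2$ to $1-\varepsilon$. It exceeds $1/2$ over every prime field with $q\ge641$. Part (b) gives primes a level of distribution arbitrarily close to $1$, for all moduli, in large fixed characteristic.

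For $p>m$ we have $\delta=0$, and the exponent $(h+1)/2$ cannot be lowered in general. To see this, take $m$ an odd prime, $Q=1$, $k=2$ and $A=T^m$. Then $m\pi(A)+1$ counts the zeros of the nondegenerate quadratic form $\operatorname{Tr}(x^2)$ on the hyperplane $\operatorname{Tr}x=0$. It therefore equals $q^h\pm(q-1)q^{(h-1)/2}$. In the particular case $k=k'=1$, (1) and Theorem 1 are sharper than Theorem 2.

The proof of Theorem 2 follows the vanishing-cycles strategy of [S1, S2], with two new ingredients:

* an exponential Betti number bound on every affine space of polynomials (§4);
* a proof that the naive compactification is étale locally a constant family outside a small set (§5).

Throughout, $\kappa=\overline{\mathbb F}_q$, and sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves with $\ell\ne p$. Cohomology is geometric, and we fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

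## 2. Proof of Theorem 1

Let $m\ge3$, and let $\psi$ be a nontrivial additive character of $\mathbb F_q$. By the Hasse–Davenport relation, the Kloosterman sheaf $\mathrm{Kl}_m$ has trace function $y\mapsto\sum_{\mathrm N x=y}\psi(\operatorname{Tr}x)$. Its monodromy at $0$ is a single unipotent block, and Frobenius acts trivially on the invariant line [K2].

Let $\mathcal G_b$ be the direct image to $\mathbb A^1$ of $[u\mapsto bu^m]^*\mathrm{Kl}_m$. Let $\mathcal V_b$ be its Fourier transform, normalized to have trace function $-q^{-1}\sum_u\psi(-au)t_{\mathcal G_b}(u)$. Orthogonality of characters gives

$$N_m(a,b)=\frac{q^{m-1}-1}{q-1}-\operatorname{tr}(\mathrm{Frob}_a\mid\mathcal V_b),\tag{2}$$

and likewise over every finite extension of $\mathbb F_q$.

Geometrically, $\mathcal V_b$ is the pullback of $\mathcal V_1$ under $a\mapsto ab^{-1/m}$. Hence [RW, Theorem 2.1], which treats $b=1$, gives the following facts.

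1. $\mathcal V_b$ is the direct image of a geometrically irreducible lisse sheaf on $\{a^m\ne m^mb\}$, of rank $m-1$ and pure of weight $m-2$.
2. Its monodromy at $\infty$ is a single unipotent block.
3. If $p\nmid m$, its stalks at the points $a^m=m^mb$ have dimension $m-2$.
4. For even $m$, its determinant is geometrically isomorphic to $\mathcal L$. Here $\mathcal L$ is trivial if $p\mid m$, and is the Kummer sheaf $\mathcal L_{\eta(a^m-m^mb)}$ otherwise.

Let $m$ be even. We find the arithmetic determinant by the argument that [RW] use for $b=1$. By Fourier inversion, $H^1_c(\mathbb A^1,\mathcal V_b)$ is the stalk of $\mathcal G_b$ at $0$, a line with trivial Frobenius action. The line $\mathcal V_b^{I_\infty}$ injects into it, because $\mathcal V_b$ has no global sections. By fact 2, the Frobenius eigenvalues at $\infty$ are therefore $1,q,\dots,q^{m-2}$. Also $\mathcal L$ is unramified at $\infty$ with trivial Frobenius, since $a^m-m^mb$ is monic of even degree in $a$. Comparing at $\infty$ gives

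$$\det(\mathrm{Frob}_a\mid\mathcal V_b)=\eta(a^m-m^mb)\,q^{(m-1)(m-2)/2}\qquad(a\ne0,\ a^m\ne m^mb).$$

For such $a$, divide the eigenvalues of $\mathrm{Frob}_a$ by $q^{(m-2)/2}$. We get an odd number of complex numbers of modulus $1$, with product $\epsilon=\eta(a^m-m^mb)$. This multiset is stable under conjugation, since all its power sums are real by (2). If $\epsilon=-1$, then $-1$ has odd multiplicity. If $\epsilon=1$, then $-1$ has even multiplicity, so $1$ has odd multiplicity. In both cases $\epsilon$ occurs. Bounding the other $m-2$ eigenvalues trivially proves the inequality.

If $a^m=m^mb$, then $p\nmid m$. The inequality follows from fact 3, since the stalk has weights at most $m-2$ [D, 1.8.1].

Next, $N_m-mP_m$ counts the relevant elements lying in some $\mathbb F_{q^n}$ with $n=m/j$ and $j$ prime. Here $2\le n\le m/2$. Since $a\ne0$, we have $j\ne p$. The trace from $\mathbb F_{q^n}$ is then determined, and the norm has at most $j$ values. This leaves at most $jq^{n-2}$ characteristic polynomials, hence at most $mq^{n-2}$ elements. Summing over $n$ gives at most $2mq^{m/2-2}$.

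For optimality, fix $a,b\neq0$ with $a^m\ne m^mb$. By Dirichlet's approximation theorem, there are even $e$ for which the $e$-th powers of all the normalized eigenvalues are arbitrarily close to $1$. Applying (2) over $\mathbb F_{q^e}$ proves both optimality claims. ∎

## 3. Sheaves for the von Mangoldt function

Identify $\mathbb P^m$ with the space of nonzero binary forms of degree $m$, up to scalars. Let $\mathcal P$ be the direct image of the constant sheaf from the universal zero scheme, which is finite over $\mathbb P^m$. Its stalk at $f$ is the space of functions on the distinct roots of $f$. Put

$$\mathcal R=\mathcal P/\text{constants},\qquad \mathcal F_i=\textstyle\bigwedge^i\mathcal R,\qquad \mathcal F=\bigoplus_{i=0}^{m-1}\mathcal F_i.$$

These sheaves are pointwise pure of weight $0$. Their pullbacks to a family of forms depend only on the zero scheme of that family, viewed as an abstract finite scheme over the base.

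Let $f$ be monic of degree $m$, with distinct prime factors of degrees $d_1,\dots,d_r$. Then $\det(1-x\,\mathrm{Frob}\mid\mathcal R_f)=\prod_j(1-x^{d_j})/(1-x)$. Setting $x=1$ gives

$$\Lambda(f)=\sum_i(-1)^i\operatorname{tr}(\mathrm{Frob}_f\mid\mathcal F_i).\tag{3}$$

This identity appears in [S1], where it is credited to Matei.

Let $\mathrm{sym}:(\mathbb P^1)^m\to\mathbb P^m$ be the quotient by $S_m$, and let $\mathrm{std}$ be the standard representation of $S_m$. Then

$$\mathcal F_i\cong\bigl(\mathrm{sym}_*\overline{\mathbb Q}_\ell\otimes\textstyle\bigwedge^i\mathrm{std}\bigr)^{S_m}.\tag{4}$$

This is clear for $i=1$. In general, multiplication defines a map from left to right. On stalks it is $\bigwedge^i(\mathrm{std}^H)\to(\bigwedge^i\mathrm{std})^H$ for a Young subgroup $H$, and this is bijective because $H$ is generated by reflections.

Let $Y\to\mathbb P^m$ be a morphism from a smooth connected variety. Since $\mathrm{sym}$ is a finite flat map of smooth varieties, $Y\times_{\mathbb P^m}(\mathbb P^1)^m$ is a local complete intersection of pure dimension $\dim Y$. Its constant sheaf, shifted by $\dim Y$, is therefore perverse [KW, III.6.5]. By (4), so is $\mathcal F|_Y[\dim Y]$. Artin's vanishing theorem gives

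$$H^j_c(Y,\mathcal F)=0\quad\text{for } j<\dim Y,\ \text{ if $Y$ is affine.}\tag{5}$$

## 4. An exponential bound for Betti numbers

An *affine subspace* of $\mathbb P^m$ means a linear subspace minus one of its hyperplanes.

**Proposition 4.** *Every affine subspace $L\subset\mathbb P^m_\kappa$ of dimension $h<m$ satisfies*

$$\sum_j\dim H^j_c(L,\mathcal F)\le7\cdot5^m.$$

Steps 1 and 2 follow the method of Wan and Zhang [WZ], which combines weak Lefschetz with perverse degeneration.

*Proof.* Let $\beta_d$ be the maximum of $\dim H^d_c(L',\mathcal F)$ over all affine subspaces $L'$ of dimension $d$.

**Step 1: reduction to the middle degree.** Let $\mathcal G$ be the extension by zero of $\mathcal F|_L$ to the closure $\bar L$. For a general hyperplane $\iota:H\hookrightarrow\bar L$, generic base change gives $\iota^!\mathcal G\cong\iota^*\mathcal G(-1)[-2]$. Since $\bar L\setminus H$ is affine, $H^j(\bar L\setminus H,\mathcal G)=0$ for $j>h$. Hence the Gysin map

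$$H^{j-2}_c(L\cap H,\mathcal F)(-1)\to H^j_c(L,\mathcal F)$$

is surjective for $j>h$. Iterating gives $\dim H_c^{h+j}(L,\mathcal F)\le\beta_{h-j}$ for $0\le j\le h$. By (5), it suffices to bound $\sum_{d<m}\beta_d$.

**Step 2: reduction to general subspaces.** Write a $d$-dimensional affine subspace as $\{F_0+\sum_{i=1}^d u_iF_i\}$, with $F_0,\dots,F_d$ linearly independent forms. Join this tuple to a general tuple by a line. We obtain a family $f:S\times\mathbb A^d\to S$ of affine subspaces over an open set $S\subset\mathbb A^1$.

By (5), $R^jf_!\mathcal F=0$ for $j<d$. The Leray spectral sequence and (5) then give

$$H^0_c(S,R^df_!\mathcal F)=H^d_c(S\times\mathbb A^d,\mathcal F)=0.$$

So $R^df_!\mathcal F$ has no punctual sections, and each stalk has dimension at most the generic rank. By excision,

$$\beta_d\le b_d+b_{d-1},$$

where $b_d=\dim H^d(\bar L_d,\mathcal F)$ for a general linear subspace $\bar L_d$ of dimension $d$, and $b_{-1}=0$.

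**Step 3: passage to characteristic zero.** Put $c=m-d$ and $X_d=\mathrm{sym}^{-1}(\bar L_d)$. We claim that $X_d$ is smooth, in every characteristic.

The points of $(\mathbb P^1)^m$ with exactly $r$ distinct coordinates form a set of dimension $r$, on which the differential of $\mathrm{sym}$ has rank $r$. Consider pairs $(x,H)$ in which $H$ is a hyperplane through $\mathrm{sym}(x)$ containing the image of the differential at $x$. They form a set of dimension at most $r+(m-1-r)=m-1$.

For each such pair, the subspaces with $\mathrm{sym}(x)\in\bar L_d\subset H$ form a family of dimension $d(c-1)$. The total, $m-1+d(c-1)$, is less than the dimension $(d+1)c$ of the Grassmannian. This proves the claim.

The open subset of the Grassmannian over $\mathbb Z[1/\ell]$ on which $X_d$ is smooth is connected. By smooth proper base change and (4), we may compute $b_d$ over $\mathbb C$.

**Step 4: the Euler characteristic.** Put $\chi_d=\chi(\bar L_d,\mathcal F)$. By (4) and the Lefschetz fixed point formula,

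$$\chi_d=\frac1{m!}\sum_{\sigma\in S_m}\det(1+\sigma\mid\mathrm{std})\,\chi(X_d^\sigma).$$

Let $\sigma$ have cycle lengths $n_1,\dots,n_r$. The determinant is $2^{r-1}$ if all the $n_i$ are odd, and is $0$ otherwise. By Bertini's theorem, $X_d^\sigma$ is a smooth intersection in $(\mathbb P^1)^r$ of $c$ divisors of class $D=\sum n_iH_i$, where $H_i$ is the point class of the $i$-th factor. Therefore

$$\chi(X_d^\sigma)=\int\prod_i(1+2H_i)\Bigl(\frac D{1+D}\Bigr)^c,\qquad \int\prod_i(1+2H_i)\,D^j=j!\,[y^j]\prod_i(2+n_iy).$$

The exponential formula gives

$$\sum_{m\ge0}\frac{x^m}{m!}\sum_{\substack{\sigma\in S_m\\ \text{all }n_i\text{ odd}}}2^r\prod_i(2+n_iy)=\Bigl(\frac{1+x}{1-x}\Bigr)^2\exp\Bigl(\frac{2xy}{1-x^2}\Bigr).$$

So in the generating function, $D^j$ is replaced by $(2x/(1-x^2))^j$. This yields

$$2\chi_d=[x^m]\Bigl(\frac{1+x}{1-x}\Bigr)^2\Bigl(\frac{2x}{1+2x-x^2}\Bigr)^{c}.$$

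Cauchy's estimate on $|x|=1/5$ gives $|\chi_d|\le\frac98\,5^m(5/7)^c$.

The case $c=0$ gives $\chi(\mathbb P^m,\mathcal F)=2m$. This is also the total dimension of $H^*(\mathbb P^m,\mathcal F)$, which lies in even degrees by (4). Apply weak Lefschetz and Poincaré duality to $X_d\subset(\mathbb P^1)^m$. They show that $H^j(\bar L_d,\mathcal F)$ is isomorphic to $H^j(\mathbb P^m,\mathcal F)$ for $j<d$, and to $H^{j+2c}(\mathbb P^m,\mathcal F)$ for $j>d$. Hence $b_d\le|\chi_d|+2m$, and

$$\sum_{d<m}\beta_d\le2\sum_{d<m}b_d\le\tfrac{45}8\,5^m+4m^2\le7\cdot5^m.\qquad∎$$

## 5. Local triviality at infinity

Let $\mathcal A\subset\mathbb A^m$ be the variety of monic polynomials of degree $m$ coprime to $Q$, regarded as binary forms. Let $M$ be the binary form with divisor $\operatorname{div}_0(Q)+(k+1)\infty$. It has degree $m-h+1$ and has $\nu+1$ distinct zeros. It is coprime to every $A\in\mathcal A$.

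Give $\mathbb P^h$ homogeneous coordinates $(U:t)$, where $U$ is a form of degree $h-1$. Consider the morphism

$$\mathcal A\times\mathbb P^h\to\mathbb P^m,\qquad (A,(U:t))\mapsto F=MU+tA.$$

Pull $\mathcal F_i$ back to $\{t\ne0\}$ and extend by zero, obtaining a sheaf $K_i$ on $\mathcal A\times\mathbb P^h$. Put $\mathcal H_i^j=R^j\mathrm{pr}_{1*}K_i$. Its stalk at $A$ is $H^j_c(I(A),\mathcal F_i)$, where $I(A)$ is viewed as an affine subspace of $\mathbb P^m$.

**Proposition 5.** *For $j>h+\delta+1$, the pullback of $\mathcal H^j_i$ to any smooth curve $S\to\mathcal A$ is lisse.*

Removing vanishing cycles by local triviality is an idea used in [S2] and [SS2]. Our trivialization is different: we absorb a change of $A$ by a nonlinear substitution in the variable.

We work over $\kappa$ and fix $A_0\in\mathcal A(\kappa)$. Choose an affine coordinate $z$ on $\mathbb P^1$ whose point at infinity is not a zero of $M$, and scale $M(z)$ to be monic. Let $Y\subset\mathbb P^h$ be the chart on which $U(z)$ is monic of degree $h-1$. Finitely many such charts, for different choices of $z$, cover the hyperplane $t=0$.

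Let $M_0$ be the product of the distinct linear factors of $M$. For a point $(U_0,0)\in Y$, write

$$U_0=U_1U_2^{\,p}\prod_{j=1}^r(z-w_j)^{a_j}.\tag{6}$$

Here $U_1$ and $U_2$ are monic, and every root of $U_1$ is a root of $M$ and has multiplicity less than $p$ in $U_1$. The $w_j$ are distinct and are not roots of $M$, and $0<a_j<p$. Put

$$\theta=\frac{(MU_0)'}{MU_0}-\frac{A_0'}{A_0}=\frac{(MU_1)'}{MU_1}-\frac{A_0'}{A_0}+\sum_{j=1}^r\frac{a_j}{z-w_j}.$$

The function $M_0\theta$ is regular at the roots of $M$. Let $B$ be the monic divisor of $M$ that generates the same ideal of $\kappa[z]/M$ as $M_0\theta$. Call $U_0$ *good* if $\deg B\le r+1$, and *bad* otherwise.

**Lemma 6.** *If $U_0$ is good, there are a pointed scheme $(C,o)$ and étale $\mathcal A$-morphisms $\alpha,\beta:C\to\mathcal A\times Y$ such that $\alpha(o)=(A_0,U_0,0)$ and*

$$\alpha^*K_i\cong\beta^*\mathrm{pr}_2^*\bigl(K_i|_{\{A_0\}\times Y}\bigr)\quad\text{for all } i.$$

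*Proof.* Let $\Gamma$ be the affine space of triples $(\xi,W,\lambda)$, where $\xi=M_0\xi_1$ with $\deg\xi_1<m$, where $\deg W<h-1$, and where $\lambda$ is a scalar. Put $\tau(z)=z+\xi(z)$. This polynomial fixes every root of $M$. Define

$$U_\tau(z)=\prod_{U(w)=0}(z-\tau(w)),\qquad E=\prod_{(MU)(w)=0}\frac{\tau(z)-\tau(w)}{z-w},$$

with roots counted with multiplicity. By symmetry, both are polynomials in $z$ and in the coefficients of $U$ and $\xi$. They satisfy $M(\tau)U_\tau(\tau)=MUE$. Put

$$\widetilde F=M\cdot(U_\tau+tW)+\lambda tA_0,\qquad \Theta=M(\tau)W(\tau)+\lambda A_0(\tau)-AE.$$

Then

$$\widetilde F(\tau(z))=FE+t\,\Theta.\tag{7}$$

Near $t=0$ the leading coefficient of $F$ is invertible. So the condition $\Theta\equiv0\pmod F$ consists of $m$ equations on an open subset of $\mathcal A\times Y\times\Gamma$. They hold whenever $A=A_0$ and $(\xi,W,\lambda)=(0,0,1)$. In particular they hold at $o=(A_0,U_0,0;0,0,1)$.

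The derivative of these equations at $o$ along $\Gamma$ is

$$(\xi,W,\dot\lambda)\longmapsto MW+\dot\lambda A_0+\xi A_0'-A_0\sum_{(MU_0)(w)=0}\frac{\xi(z)-\xi(w)}{z-w}\ \in\ \kappa[z]/(MU_0).$$

We claim that it is surjective. The terms $MW$ give all multiples of $M$, so we may work modulo $M$. After division by the unit $A_0$, the expression becomes

$$\dot\lambda-\xi_1M_0\theta+\sum_{j=1}^r\frac{a_j\,\xi(w_j)}{z-w_j}.$$

Since $\deg M+r\le m$, the residue $\xi_1\bmod M$ and the values $\xi(w_j)$ can be chosen independently. The image is therefore

$$(B)+\Bigl\{P\Big/\prod_j(z-w_j):\ \deg P\le r\Bigr\}.$$

This is all of $\kappa[z]/M$, because $\deg B\le r+1$. The claim follows.

Choose an $m$-dimensional affine subspace $\Gamma'\subset\Gamma$ through $(0,0,1)$ on which the derivative is bijective. Let $C\subset\mathcal A\times Y\times\Gamma'$ be defined by $\Theta\equiv0\pmod F$. The projection $\alpha=(A,U,t)$ is étale at $o$, by the Jacobian criterion. Put

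$$\beta=(A,\ U_\tau+tW,\ \lambda t).$$

The maps $\alpha$ and $\beta$ have the same first coordinate, and they agree on $\{A_0\}\times Y\times\{(0,0,1)\}$. Hence $d\beta\circ d\alpha^{-1}$ is unipotent at $o$, so $\beta$ is also étale there.

By (7), the substitution $z\mapsto\tau(z)$ defines a homomorphism

$$\mathcal O_C[z]/(\widetilde F)\to\mathcal O_C[z]/(F).$$

Near $o$ both algebras are free of rank $m$, and at $o$ the homomorphism is the identity. Shrink $C$ so that it is an isomorphism, $\lambda$ is invertible, and $\alpha,\beta$ are étale. Then $F$ and $\widetilde F$ have isomorphic zero schemes over $C$, and the loci $t=0$ and $\lambda t=0$ coincide. By §3, this gives the required isomorphism of sheaves. ∎

**Lemma 7.** *The bad $U_0$ lie in a closed set of dimension at most $\delta-1$. There are none if $\delta=0$.*

*Proof.* For bad $U_0$, choose a divisor $B_1=\prod_v(z-v)^{e_v}$ of $B$ of degree exactly $r+1$. The data $U_1$, $\deg U_2$, $r$, $(a_j)$ and $B_1$ have finitely many possible values. Fix one choice that occurs, and put $n=\sum_v\lceil e_v/p\rceil\ge1$.

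The tuple $(w_j)$ lies in the scheme of distinct non-roots of $M$ satisfying $M_0\theta\equiv0\pmod{B_1}$. Let $(\dot w_j)$ be a tangent vector to this scheme, and put

$$\gamma=\sum_j\frac{a_j\dot w_j}{z-w_j}.$$

The variation of $\theta$ is $-\gamma'$, so $M_0\gamma'\equiv0\pmod{B_1}$. Thus the $i$-th Taylor coefficient of $\gamma$ at $v$ vanishes whenever $i<e_v$ and $p\nmid i$.

It follows that for every constant $c$, the class of $c+\gamma$ lies in a fixed $n$-dimensional subspace of $\kappa[z]/B_1$. The linear map $(c,\dot w)\mapsto c+\gamma\bmod B_1$ is injective, since the numerator of $c+\gamma$ has degree at most $r<\deg B_1$. So every tangent space has dimension at most $n-1$, and hence so does the scheme. Allowing $U_2$ to vary, the bad $U_0$ of this type form a set of dimension at most $\deg U_2+n-1$.

It remains to show that $\deg U_2+n\le\delta$.

First, there are at most $\nu+1$ points $v$, and $r+1+p\deg U_2\le h$ by (6). Hence

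$$\deg U_2+n\le\deg U_2+\lceil(r+1)/p\rceil+\nu\le\lceil h/p\rceil+\nu.$$

Second, if $e_v>0$ then $\theta$ has residue zero at $v$, so $p$ divides $\operatorname{ord}_v(MU_1)$. This order is at least $e_v$, hence at least $p\lceil e_v/p\rceil$. Therefore $p(\deg U_2+n)\le\deg(MU_0)=m$. ∎

*Proof of Proposition 5.* Let $s\in S(\kappa)$ map to $A_0$. Remove from $\{A_0\}\times\mathbb P^h$ the open images of all the maps $\alpha$ of Lemma 6, and call the remaining closed set $\Sigma$. By Lemma 7, $\Sigma$ meets the hyperplane $t=0$ in dimension at most $\delta-1$. Since $\Sigma$ is projective, $\dim\Sigma\le\delta$.

Let $\Phi$ be the complex of vanishing cycles of $K_i$ for $S\times\mathbb P^h\to S$ at $s$. Vanishing cycles commute with étale pullback, and they vanish for a constant family [SGA4½, Th. finitude, 2.16]. So $\Phi$ is supported on $\Sigma$.

Moreover $\Phi[h]$ is semiperverse ([I, 4.6]; see also [S1, §2]). The support of $\mathcal H^a(\Phi)$ therefore has dimension at most $\min(\delta,h-a)$. Thus $H^b(\mathbb P^h,\mathcal H^a(\Phi))=0$ for $b>\delta+h-a$, and so $H^j(\mathbb P^h,\Phi)=0$ for $j>h+\delta$.

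By the long exact sequence of vanishing cycles, the specialization map of $\mathcal H_i^j$ at $s$ is an isomorphism for $j>h+\delta+1$. ∎

## 6. Proof of Theorem 2

We now use weights to pass from lisseness to constancy. Let $X/\mathbb F_q$ be smooth and geometrically connected. The Grothendieck group of mixed lisse sheaves on $X$ is free on the irreducible ones, and these are pure [D, 3.4.1]. For a class $V$, write $t_V$ for its trace function and $V^{>w}$ for its part of weight greater than $w$. Taking this part commutes with pullback.

**Lemma 8.** *If $\sum_{x\in X(\mathbb F_{q^e})}|t_V(x)|^2=O(q^{e(\dim X+w)})$ as $e\to\infty$, then $V^{>w}=0$.*

*Proof.* This is the standard orthogonality argument. Suppose that the top weight of $V$ is $w'>w$. Write its weight $w'$ part as $V'=\sum c_j[\mathcal E_j]$, with distinct irreducible $\mathcal E_j$. The hypothesis implies

$$u_e:=q^{-e(\dim X+w')}\sum_x|t_{V'}(x)|^2\to0.$$

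The trace formula and Deligne's theorem [D, 3.3.1] give

$$u_e=\sum_{i,j}c_ic_j\operatorname{tr}\bigl(\mathrm{Frob}^e\mid(\mathcal E_i\otimes\mathcal E_j^\vee)_{\pi_1^{\rm geom}}\bigr)+o(1).$$

All the eigenvalues here have modulus $1$. Each $\mathcal E_i\otimes\mathcal E_j^\vee$ is semisimple. By Schur's lemma, the eigenvalue $1$ occurs once if $i=j$ and does not occur otherwise. So the Cesàro means of $u_e$ tend to $\sum c_j^2>0$, a contradiction. ∎

Put $\Psi(A)=\sum_{f\in I(A)}\Lambda(f)$ and $\omega=h+\delta+1$. By (3) and the trace formula,

$$\Psi(A)=\sum_{i,j}(-1)^{i+j}\operatorname{tr}(\mathrm{Frob}_A\mid\mathcal H^j_i).\tag{8}$$

The sheaf $\mathcal H_i^j$ is mixed of weights at most $j$ [D, 3.3.1].

**The mean square.** The sets $I(A)$ correspond bijectively to the elements of the Hayes group $G$ [H], which has order $q^k\varphi(Q)$. For each nontrivial character $\chi$ of $G$, Weil's theorem gives $|\sum_{\deg f=m}\Lambda(f)\chi(f)|\le mq^{m/2}$. By Parseval's identity, the variance of $\Psi$ on $\mathcal A(\mathbb F_q)$ is at most $m^2q^m/|G|$. The same argument over $\mathbb F_{q^e}$ gives variance $O(q^{eh})$.

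Let $\mathcal A^\circ$ be a dense open set on which all the $\mathcal H^j_i$ are lisse, and put $V=\sum(-1)^{i+j}[\mathcal H^j_i]$ there. Apply Lemma 8 to $\mathrm{pr}_1^*V-\mathrm{pr}_2^*V$. Since $\omega>h$, we obtain

$$\mathrm{pr}_1^*V^{>\omega}=\mathrm{pr}_2^*V^{>\omega}\quad\text{on }\mathcal A^\circ\times\mathcal A^\circ.\tag{9}$$

**Comparison of two classes.** Let $A\in\mathcal A(\mathbb F_q)$. For large $n$, the curve $s\mapsto A+\sum_{i<m}s^{n^i}T^i$ meets $\mathcal A^\circ$. Indeed, a nonzero polynomial of degree less than $n$ stays nonzero under this substitution. Let $S\subset\mathbb A^1$ be the preimage of $\mathcal A$; it contains $0$.

By Proposition 5, $V_S=\sum_i\sum_{j>\omega}(-1)^{i+j}[\mathcal H^j_i|_S]$ is a class of lisse sheaves on all of $S$. The omitted sheaves have weights at most $\omega$. So $V_S^{>\omega}$ agrees with the pullback of $V^{>\omega}$ on a dense open subset of $S$.

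Do the same for a second point $A'\in\mathcal A(\mathbb F_q)$, obtaining $S'$. By (9), the classes $\mathrm{pr}_1^*V_S^{>\omega}$ and $\mathrm{pr}_2^*V_{S'}^{>\omega}$ agree on a dense open subset of $S\times S'$. The fundamental group of that subset surjects onto $\pi_1(S\times S')$, so they agree everywhere.

Evaluating at $(0,0)$ shows that the eigenvalues of weight greater than $\omega$ contribute equally to (8) for $A$ and for $A'$. By Proposition 4, each of these two sums has at most $7\cdot5^m$ other eigenvalues. Hence

$$|\Psi(A)-\Psi(A')|\le14\cdot5^mq^{\omega/2}.$$

The average of $\Psi(A')$ is $(q^m-\nu_m)/|G|$, where $\nu_m\le m$ is the number of roots of $Q$ in $\mathbb F_{q^m}$. Therefore

$$\Bigl|\Psi(A)-\frac{q^{m-k}}{\varphi(Q)}\Bigr|\le15\cdot5^mq^{\omega/2}.\tag{10}$$

**Proper prime powers.** For each prime $j\mid m$, we count the monic $u$ of degree $n=m/j$ with $u^j\in I(A)$.

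Suppose $j\ne p$. Then the first $\min(k,n)$ coefficients of $u$ are determined. Let $Q_1$ be the product of $n$ of the maximal prime-power factors of $Q$, or of all of them if there are fewer than $n$. By Hensel's lemma, $u\bmod Q_1$ has at most $j^n$ possible values. Either $Q_1=Q$ or $\deg Q_1\ge n$. So the number of $u$ is at most

$$j^nq^{\max(0,\,n-k-\deg Q)}\le(3/2)^mq^{h/2}.$$

Suppose $j=p$. The $p$-th powers in $I(A)$, if there are any, form a coset of the vector space $\mathbb F_q[T^p]\cap\{QU:\deg U<h\}$. The nonzero elements of this space have at most $\lceil h/p\rceil$ different degrees. So its dimension is at most $\lceil h/p\rceil\le(h+1)/2$.

Summing over $j$ gives

$$0\le\Psi(A)-m\pi(A)\le m^2(3/2)^mq^{(h+1)/2}\le5^mq^{\omega/2}.$$

Together with (10), this proves Theorem 2. ∎

*Proof of Corollary 3.* We have $q^{m-k}/\varphi(Q)\ge q^h$ and $h\ge\varepsilon m$.

In case (a), $\delta\le h/p+2$, so the relative error is at most $16q^{3/2}\bigl(25q^{-\varepsilon(1-1/p)}\bigr)^{m/2}$.

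In case (b), $\delta\le m/p$, so the relative error is at most $16q^{1/2}\bigl(25q^{1/p-\varepsilon}\bigr)^{m/2}$. ∎
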